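# Character degrees over finite local rings: independence of the ring at all levels, and a counterexample to Onn's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbb G$ be an affine group scheme of finite type over $\mathbb Z$, and let $\mathcal O$ be a compact discrete valuation ring. We prove that the complex group algebras of all the groups $\mathbb G(\mathcal O/\pi^r)$ depend only on $r$ and the residue field, once the residue characteristic exceeds a bound depending only on $\mathbb G$. This yields the rationality of representation zeta functions in large positive characteristic. We also disprove Onn's conjecture that no bound is needed for $\mathrm{GL}_n$. For every prime $p\ge 41$, the groups $\mathrm{GL}_n(\mathbb Z/p^{10})$ and $\mathrm{GL}_n(\mathbb F_p[t]/t^{10})$ have different sets of character degrees for infinitely many $n$.

## 1. Introduction

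Throughout, $\mathcal O$ is a complete discrete valuation ring with uniformiser $\pi$, valuation $v$ and finite residue field $k$ of order $q$ and characteristic $p$. Put $\mathcal O_r=\mathcal O/\pi^r$, and let $W(k)$ be the ring of Witt vectors. For a finite group $G$, the function
$$\zeta_G(s)=\sum_{\chi\in\operatorname{Irr}G}\chi(1)^{-s}$$
determines, and is determined by, the algebra $\mathbb C[G]$.

Onn [On] conjectured that $\mathbb C[\mathrm{GL}_n(\mathcal O_r)]$ depends on $\mathcal O$ only through $q$. For other reductive groups and large $p$, the question is asked in [BDOP, §8.4] and by Stasinski and Vera-Gajardo [SV, §5]. The best previous results are the following; see also [Si2].

- **Length two.** Independence of the ring holds for $\mathrm{GL}_n$ [Si1], for reductive groups in very good characteristic [SV], and for $\mathrm{SL}_n$ [St].
- **Fixed length.** Hadas [Had] proved that $\mathbb C[\mathbb G(k[t]/t^r)]\cong\mathbb C[\mathbb G(W_r(k))]$ when $p$ exceeds a bound depending on $\mathbb G$ *and on $r$*.
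- **All lengths.** Independence is known for $\mathrm{GL}_2$ [On] and for $\mathrm{SL}_2$ with $p$ odd [Ja]. Onn, Prasad and Singla [OPS], extending [AKOV1], proved it in type $A_2$ for $p>3$. For Chevalley groups and large $p$, the number of conjugacy classes is independent of the ring [BDOP].
- **Failures.** Independence fails for some groups $\mathrm{SL}_n$ with $p\mid n$ and $p\le3$ [HS, Ro]. These primes are not very good.

Our first theorem removes the dependence on $r$ from Hadas's theorem, and allows arbitrary ramification.

**Theorem A.** *Let $\mathbb G$ be an affine group scheme of finite type over $\mathbb Z$. There is $p_0=p_0(\mathbb G)$ such that, if $\mathcal O$ and $\mathcal O'$ have the same residue field and $p>p_0$, then*
$$\mathbb C[\mathbb G(\mathcal O_r)]\cong\mathbb C[\mathbb G(\mathcal O'_r)]\qquad\text{for every }r\ge1.$$
*The same holds for unramified reductive groups of any fixed type, such as unitary groups.*

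Since all levels are treated at once, we can pass to compact groups. Jaikin-Zapirain [Ja] proved a rationality theorem for $p$-adic analytic groups. The problem of an analogue in positive characteristic is raised in [SZ, §1].

**Theorem B.** *Fix $n$ and $D$, and let $p$ be large in terms of them. Let $\Gamma\le \mathrm{GL}_n(\mathcal O)$ be a subgroup defined by polynomial equations of degree at most $D$ over $\mathcal O$. If $\Gamma$ has finitely many continuous irreducible characters of each degree, then*
$$\zeta_\Gamma(s)=\sum_{i=1}^m n_i^{-s}f_i(p^{-s})$$
*for some positive integers $n_i$ and rational functions $f_i$ over $\mathbb Q$. This applies in particular to $\mathbb G(\mathbb F_q[[t]])$ for every semisimple $\mathbb G$ over $\mathbb Z$ and all large $p$.*

Our last theorem shows that Onn's conjecture is false.

**Theorem C.** *Let $r=10$ or $r\ge12$, and let $p>4r$. For infinitely many $n$, some irreducible character degree of $\mathrm{GL}_n(k[t]/t^r)$ is not an irreducible character degree of $\mathrm{GL}_n(W_r(k))$.*

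Thus $p_0(\mathrm{GL}_n)$ is unbounded as $n$ grows. We do not obtain an explicit $p_0$, and we do not determine the least $r$ at which the conjecture fails.

**Methods.** For Theorem A we parametrise characters by pairs consisting of a subgroup and a linear character, as in [HMR, SZ]. In characteristic $p$ there is no logarithm with which to describe the linear characters. The key point is that we only need to know on which members of a certain family of subgroups a linear character is trivial. These patterns can be counted by inclusion–exclusion from boundedly many subgroups at a time (Lemma 4.1).

For Theorem C we show that a single character degree can encode a whole configuration of matrices of size at most two. Sections 5–7, which do this, are independent of Sections 2–4.

Both proofs use Clifford theory [Is, Ch. 6] and the following lemma.

**Lemma 1.1.** *Let $Q$ be a normal $p$-subgroup of a finite group $S$, and let $\theta\in\operatorname{Irr}Q$ be $S$-invariant. Suppose that either*

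1. *$S/Q$ is a product of groups $\mathrm{GL}_a(q^d)$ and $p\ge5$; or*
2. *$S/Q\cong\Lambda/O_p(\Lambda)$ for some $\Lambda\le\mathrm{GL}_n(k)$, and $p$ is large in terms of $n$.*

*Then $\theta$ extends to a character $\tilde\theta$ of $S$. The irreducible characters of $S$ over $\theta$ are the distinct characters $\tilde\theta\tau$ with $\tau\in\operatorname{Irr}(S/Q)$.*

*Proof.* The obstruction in $H^2(S/Q,\mathbb C^\times)$ has $p$-power order [Is, 6.28, 11.7], so it suffices to show that this group has order prime to $p$. For $p\ge5$, quasisimple groups of Lie type in characteristic $p$ have Schur multipliers of order prime to $p$ [GLS, §6.1]. In case 1, restrict to the product of the groups $\mathrm{SL}_a(q^d)$, which has index prime to $p$.

In case 2, [LP, Theorem 0.2] gives normal subgroups $\Lambda_3\le\Lambda_2\le\Lambda_1$ of $\Lambda$. Here $[\Lambda:\Lambda_1]$ is bounded in terms of $n$, $\Lambda_1/\Lambda_2$ is a product of simple groups of Lie type in characteristic $p$, $\Lambda_2/\Lambda_3$ has order prime to $p$, and $\Lambda_3$ is a $p$-group. For large $p$ we have $\Lambda_3=O_p(\Lambda)$, and the claim follows by restriction and inflation.

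The last assertion is [Is, 6.17]. ∎

## 2. Uniform functions

For $0\ne x\in\mathcal O$ put $\operatorname{rv}(x)=(v(x),\,\pi^{-v(x)}x\bmod\pi)$, and put $\operatorname{rv}(0)=(\infty,0)$. We evaluate polynomials over $\mathbb Z[[t]]$ in $\mathcal O$ by $t\mapsto\pi$.

Let $T_k$ and $U_k$ be arbitrary sets depending only on $k$. A family of maps $F_{\mathcal O}:\mathcal O^m\times T_k\to U_k$ is **uniform** if there are a fixed finite tuple $P$ of polynomials over $\mathbb Z[[t]]$ and maps $\Phi_k$ such that
$$F_{\mathcal O}(x,\tau)=\Phi_k(\operatorname{rv}P(x),\tau)$$
for all $(\mathcal O,\pi)$ with $p$ large. A set or statement is uniform if its indicator function is.

No condition is imposed on $\Phi_k$. The *auxiliary variable* $\tau$ may contain integers, complex numbers, or subgroups of $\mathrm{GL}_n(k)$. The level $r$ will be auxiliary, and elements of $\mathcal O_r$ will be represented by their lifts to $\mathcal O$.

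**Lemma 2.1.** *The following operations preserve uniformity.*

1. *Applying a map that depends only on $k$ to finitely many uniform functions; substituting polynomials for $x$, or uniform functions for $\tau$; and passing to $x\mapsto F(x,\cdot)$. In particular, one may quantify or sum over auxiliary variables.*
2. *Quantifying over a variable in $\mathcal O$.*
3. *Summing a complex-valued function over a variable in $\mathcal O_r$.*

*Proof.* Part 1 is immediate. For the others, fix a tuple $P(x,y)$ and consider the sets
$$Y(x,u)=\{y\in\mathcal O:\operatorname{rv}P(x,y)=u\}.$$
They form a definable family in the Denef–Pas language. By Pas's elimination of valued-field quantifiers [Pa], every definable set is uniform. Thus non-emptiness of $Y(x,u)$ is uniform, which proves 2.

By [CL] (see [CGH, §4]), for large $p$ the Haar measure of $Y(x,u)$ is given by a fixed finite sum of terms
$$\#Z(x,u)\;q^{\alpha(x,u)}\prod_j\beta_j(x,u)\prod_i(1-q^{a_i})^{-1}.$$
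Here $Z(x,u)\subseteq k^N$ and the integer-valued functions $\alpha,\beta_j$ are definable, and the $a_i$ are fixed non-zero integers. So this measure is uniform. The sum in 3 equals $q^r\sum_u\Phi_k(u,\tau)\operatorname{vol}Y(x,u)$, which proves 3. ∎

In particular, cardinalities of uniform subsets of $\mathcal O_r^m$ are uniform. A uniform function with $m=0$ depends only on $k$. Quantifying over all variables therefore gives the following principle.

**Transfer.** *Suppose that a uniform statement holds for all values of its variables when $\mathcal O=W(k)$, $\pi=p$ and $p$ is large. Then it does so for every $\mathcal O$ with $p$ large.*

Fix $n$ and $D$. A system of equations of degree at most $D$ in $n^2$ variables can be replaced by a subsystem of bounded size. Let $a$ be the coefficient vector of such a system, and let $\Gamma_a$ be its solution set in $\mathrm{GL}_n(\mathcal O)$. We restrict to the uniform set of $a$ for which $\Gamma_a$ is a subgroup. Let $G_{a,r}$ be the image of $\Gamma_a$ in $\mathrm{GL}_n(\mathcal O_r)$.

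**Theorem 2.2.** *The function $(a,r)\mapsto\zeta_{G_{a,r}}$ is uniform.*

*Proof of Theorem A from Theorem 2.2.* After inverting an integer, $\mathbb G$ is a smooth closed subgroup of some $\mathrm{GL}_n$. For large $p$ we then have $\mathbb G(\mathcal O_r)=G_{a,r}$ for a fixed integer vector $a$. The first assertion follows.

An unramified type is a pinned split reductive group over $\mathbb Z$ together with a pinned automorphism, say of order $m$. Twist the split group by the $\mathbb Z/m$-torsor $\mathrm{GL}_m\to Y=\mathrm{GL}_m/(\mathbb Z/m)$ given by cyclic permutation matrices. By Weil restriction, the twist embeds in some $\mathrm{GL}_n$ over the smooth affine scheme $Y$. By Lang's theorem, some $\bar b\in Y(k)$ has the chosen generator as its Frobenius element. Every lift $b\in Y(\mathcal O)$ of $\bar b$ gives the required group, and its coefficient vector $a$ is polynomial in $b$. Now quantify over $b$. ∎

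*Proof of Theorem B from Theorem 2.2.* By Lemma 2.1, the set of sequences $(\zeta_{G_{a,r}})_{r\ge1}$ that occur as $a$ varies depends only on $k$. Hence some closed subgroup $\Gamma'\le\mathrm{GL}_n(W(k))$ has the same number of irreducible characters of each degree as $\Gamma$. These numbers are finite, so every open subgroup of $\Gamma'$ has finite abelianisation. For such compact $p$-adic analytic groups with $p>2$, the stated form of the zeta function is the main theorem of [Ja].

For semisimple $\mathbb G$, the finiteness hypothesis holds for $\mathbb G(W(k))$ because its Lie algebra is perfect. By Theorem A it holds for $\mathbb G(k[[t]])$ too. ∎

## 3. A uniform family of inducing subgroups

In Sections 3 and 4, put $R=\mathcal O_r$, $d=n^2$ and $G=G_{a,r}$. Everything depends implicitly on the variables $(a,r)$, and "$p$ large" refers only to $n$ and $D$. A bar denotes reduction modulo $\pi$, and $N=\ker(G\to\bar G)$.

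Call $X\in M_n(\mathcal O)$ *tangent* to $\Gamma_a$ if for every $j$ there are $0\neq c\in\pi^j\mathcal O$ and $g\in\Gamma_a$ with $g\equiv1+cX\pmod{c\pi^j}$. Let $\mathfrak g\subseteq M_n(R)$ be the image of the set of tangent matrices. This set is uniform.

In characteristic zero, the tangent matrices are the integral points of the Lie algebra of the Zariski closure of $\Gamma_a$. By transfer, $\mathfrak g$ is a Lie $R$-subalgebra for every $\mathcal O$ with $p$ large.

We will repeatedly use the following consequence of Nakayama's lemma:

$$\text{any sum of submodules of }M_n(R)\text{ is the sum of at most }d\text{ of them.}\tag{3.1}$$

A *nil algebra* is a Lie $R$-subalgebra of $M_n(R)$ consisting of nilpotent matrices.

**Lemma 3.1.** *Let $\mathcal O=W(k)$ with $p$ large. The exponential induces a conjugation-equivariant bijection from the nilpotent to the unipotent matrices over $R$. For nilpotent $X$, the following hold.*

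1. *We have $e^X\equiv\sum_{j<n}X^j/j!\pmod p$. For $i\geq 1$, we have $X\equiv0$ if and only if $e^X\equiv1\pmod{p^i}$, and in that case $e^X\equiv1+X\pmod{p^{i+1}}$.*
2. *$e^X\in G$ if and only if $X\in\mathfrak g$.*
3. *$e^X$ normalises a submodule $\mathfrak a\subseteq M_n(R)$ if and only if $[X,\mathfrak a]\subseteq\mathfrak a$. In that case $(\operatorname{Ad}e^X-1)\mathfrak a=[X,\mathfrak a]$.*
4. *If $\mathfrak h$ is a nil algebra, then $H=\exp\mathfrak h$ is a group. For $X\in\mathfrak h$ and an ideal $\mathfrak a$ of $\mathfrak h$, we have $\exp(X+\mathfrak a)=e^X\exp\mathfrak a$.*
5. *In 4, $[H,H]=\exp[\mathfrak h,\mathfrak h]$, and each element of this group is a product of $d$ commutators. The induced map $\mathfrak h/[\mathfrak h,\mathfrak h]\to H/[H,H]$ is a group isomorphism.*

*Proof.* We work with preimages in $M_n(\mathcal O)$. A topologically nilpotent endomorphism $T$ of a lattice $L$ of rank $e\le d$ satisfies $T^eL\subseteq pL$. Also $v(j!)\le(j-1)/(p-1)$. So $e^T$, $\log(1+T)$ and $(e^T-1)/T$ converge in $\operatorname{End}L$, and the last is invertible. These estimates give the bijection over $\mathcal O$ and parts 1 and 3.

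Let $\mathfrak h$ be a Lie lattice of topologically nilpotent matrices. Engel's theorem, applied to $\mathfrak a/p\mathfrak a$, gives $(\operatorname{ad}\mathfrak h)^d\mathfrak a\subseteq p\mathfrak a$ for each ideal $\mathfrak a$. The degree $j$ term of the Hausdorff series has coefficients of valuation at least $-(j-1)/(p-1)$ [Bo, II, §8]. Hence, if $X,Y\in\mathfrak h$ and an ideal $\mathfrak b$ contains $[X,Y]$, then
$$\log(e^Xe^Y)\equiv X+Y+\tfrac12[X,Y],\qquad \log[e^X,e^Y]\equiv[X,Y]\pmod{[\mathfrak h,\mathfrak b]}.\tag{3.2}$$
This proves 4. The case $\mathfrak h=\mathcal OX+pM_n(\mathcal O)$, $\mathfrak a=p^rM_n(\mathcal O)$ shows that the bijection descends to $R$.

For 2, let $P$ be a defining equation of $\Gamma_a$. The power series $P(e^{zX})$ converges for $z\in\mathcal O$. If $X$ is tangent, the series vanishes identically, so $e^X\in\Gamma_a$. Conversely, if $e^X\in\Gamma_a$, the series vanishes on $\mathbb Z$ and hence identically, so $X$ is tangent.

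For 5, work over $R$ and let $X_1,\dots,X_d$ span $\mathfrak h$. Let $\mathfrak h_j$ be its lower central series, and put $H_j=\exp\mathfrak h_j$. By (3.2), $\mathfrak h/\mathfrak h_2\to H/H_2$ is a group isomorphism. Suppose $w\in H_2$ is congruent to $\prod_i[e^{X_i},h_i]$ modulo $H_{j+1}$; for $j=1$ we may take all $h_i=1$. Replace $h_i$ by $h_ie^{Z_i}$ with $Z_i\in\mathfrak h_j$. Modulo $H_{j+2}$, this multiplies the product by $\exp\sum_i[X_i,Z_i]$, which is an arbitrary element of the central subgroup $H_{j+1}/H_{j+2}$. By induction, $w$ is a product of $d$ commutators. ∎

Now let $\mathcal O$ be arbitrary, with $p$ large. An *index* is a pair $\kappa=(i,V)$, where $0\le i<r$ and $V\subseteq M_n(k)$ is a subspace. If $i=0$, we require $V$ to be a Lie algebra of nilpotent matrices. Put
$$\mathfrak g_\kappa=\{X\in\mathfrak g\cap\pi^iM_n(R):\overline{\pi^{-i}X}\in V\},$$
$$G_\kappa=\begin{cases}\{g\in G\cap(1+\pi^iM_n(R)):\overline{\pi^{-i}(g-1)}\in V\}&\text{if } i\ge1,\\ \{g\in G:\bar g\in\exp V\}&\text{if } i=0.\end{cases}$$
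Here $\exp V$ uses the truncated exponential over $k$. The $G_\kappa$ are $p$-groups. Let $\mathcal Q$ be the set of groups $G_{(0,V)}$ with $\exp V\subseteq\bar G$. Each member of $\mathcal Q$ determines its $V$, so we may treat it as an auxiliary variable.

A *parameter* is a tuple $y=(\beta,\kappa_1,\dots,\kappa_d)$, where $\beta\in M_n(R)$ and $\mathfrak g_{\kappa_1}\subseteq\dots\subseteq\mathfrak g_{\kappa_d}$ are ideals of $\mathfrak g_{\kappa_d}$. Write $f(X)=\operatorname{tr}(\beta X)$. Let $C_j$ be the stabiliser of $f|_{\mathfrak g_{\kappa_j}}$ in $G_{\kappa_j}$. Let $\mathfrak c_j$ be the radical of the form $f([X,Y])$ on $\mathfrak g_{\kappa_j}$. Define
$$H_y=C_1\cdots C_d,\qquad \mathfrak h_y=\mathfrak c_1+\dots+\mathfrak c_d.$$
Let $H_y'$ be the set of products of $d$ commutators in $H_y$, and put $\mathfrak h'_y=[\mathfrak h_y,\mathfrak h_y]$. All these families are uniform by Lemma 2.1.

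The Jacobi identity gives $[\mathfrak c_j,\mathfrak c_i]\subseteq\mathfrak c_i$ for $i\le j$. So $\mathfrak h_y$ is a nil algebra. When $\mathcal O=W(k)$, Lemma 3.1 gives successively
$$G_\kappa=\exp\mathfrak g_\kappa,\quad C_j=\exp\mathfrak c_j,\quad H_y=\exp\mathfrak h_y,\quad H_y'=\exp\mathfrak h_y'.$$
By transfer, for every $\mathcal O$ with $p$ large, **$H_y$ is a group of order $|\mathfrak h_y|$ with derived subgroup $H_y'$.**

Fix an additive character $\psi$ of $R$ that is non-trivial on $\pi^{r-1}R$. The next lemma is Kirillov's orbit method, with Vergne's choice of polarisation.

**Lemma 3.2.** *Let $\mathcal O=W(k)$ with $p$ large, and let $Q=\exp\mathfrak q\in\mathcal Q$. The irreducible characters of $Q$ are the functions*
$$\theta_\Omega(e^X)=|\Omega|^{-1/2}\sum_{f\in\Omega}\psi(f(X)),$$
*where $\Omega$ runs over the $Q$-orbits in $\operatorname{Hom}_R(\mathfrak q,R)$. Each is induced from a linear character of some $H_y\le Q$.*

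*Proof.* Fix $f\in\Omega$. Since $R$ is self-injective, $f=\operatorname{tr}(\beta\,\cdot)$ for some $\beta$. By Engel's theorem, the filtration $\mathfrak q\cap p^iM_n(R)$ refines to a composition series $(\mathfrak q_j)$ of the $R$-module $\mathfrak q$ consisting of ideals. Its terms have the form $\mathfrak g_\kappa$. Let $\mathfrak h$ be the sum of the radicals of $f([\cdot,\cdot])$ on the $\mathfrak q_j$. By (3.1), $\mathfrak h=\mathfrak h_y$ for some $y$.

Clearly $\mathfrak h$ is isotropic. We check that $\mathfrak h^\perp=\mathfrak h$ by induction along the series. Suppose the partial sum $L$ is its own orthogonal complement in $\mathfrak q_{j-1}$. Its complement $L^\perp$ in $\mathfrak q_j$ exceeds $L$ in length by at most one. If $X\in L^\perp\setminus L$, then $f([X,\cdot])$ kills the radical of $\mathfrak q_{j-1}$. By duality it agrees on $\mathfrak q_{j-1}$ with $f([X',\cdot])$ for some $X'\in\mathfrak q_{j-1}$. Then $X-X'$ lies in the radical of $\mathfrak q_j$ and not in $L$. So the next partial sum is $L^\perp$, and it is its own complement.

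By Lemma 3.1, $\phi=\psi\circ f\circ\log$ is a linear character of $H=H_y$. The stabiliser of $f$ in $Q$ is $\exp\mathfrak q^\perp\le H$, and $|\mathfrak h|^2=|\mathfrak q||\mathfrak q^\perp|$. So the $H$-orbit of $f$ has $[Q:H]=|\Omega|^{1/2}$ elements. It therefore consists of all extensions of $f|_{\mathfrak h}$ to $\mathfrak q$. The formula for an induced character now gives $\operatorname{Ind}_H^Q\phi=\theta_\Omega$.

These characters are orthonormal, and the squares of their degrees sum to $|Q|$. ∎

## 4. Proof of Theorem 2.2

### 4.1. Replacing characters by linear forms

Fix $y$, and write $H,H',\mathfrak h,\mathfrak h'$ without the subscript. We define *test subgroups* $H'\le K_z\le H$ and submodules $\mathfrak h'\subseteq\mathfrak k_z\subseteq\mathfrak h$ of two kinds.

For $z=(g,y')$, with $g\in G$ and $y'$ a parameter, put
$$K_z=(H\cap gH'_{y'}g^{-1})H',\qquad \mathfrak k_z=(\mathfrak h\cap g\mathfrak h'_{y'}g^{-1})+\mathfrak h'.$$
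For $z=(g,M)$, with $g\in G$, $M=G_{(0,V)}\in\mathcal Q$ and $\mathfrak m=\mathfrak g_{(0,V)}$, put
$$K_z=\{ghg^{-1}h^{-1}:h\in H\cap M\cap g^{-1}Hg\}H',$$
$$\mathfrak k_z=\{gXg^{-1}-X:X\in\mathfrak h\cap\mathfrak m\cap g^{-1}\mathfrak hg\}+\mathfrak h'.$$
In both cases $K_z/H'$ is the image of a homomorphism to $H/H'$, so $K_z$ is a subgroup. These families are uniform.

The *pattern* of a linear character $\phi$ of $H$ is $\{z:\phi(K_z)=1\}$. The pattern of a form $f\in\operatorname{Hom}_R(\mathfrak h/\mathfrak h',R)$ is $\{z:f(\mathfrak k_z)=0\}$.

**Lemma 4.1.** *For every $\mathcal O$ with $p$ large, each pattern occurs for equally many linear characters and forms.*

*Proof.* For a set $I$ of tests, put $K_I=H'\prod_{z\in I}K_z$ and $\mathfrak k_I=\mathfrak h'+\sum_{z\in I}\mathfrak k_z$. If $\mathcal O=W(k)$, the isomorphism $\mathfrak h/\mathfrak h'\cong H/H'$ carries $\mathfrak k_z$ to $K_z$, so $|K_I|=|\mathfrak k_I|$. By transfer, this equality holds for every $\mathcal O$ with $p$ large and every $I$ with $|I|\le d+1$.

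Now let $I$ be arbitrary. By (3.1), choose $J\subseteq I$ with $|J|\le d$ and $\mathfrak k_J=\mathfrak k_I$. For $z\in I$,
$$|K_{J\cup\{z\}}|=|\mathfrak k_{J\cup\{z\}}|=|\mathfrak k_J|=|K_J|.$$
Hence $K_I=K_J$, and $[H:K_I]=[\mathfrak h:\mathfrak k_I]$. These two indices count the characters and the forms whose pattern contains $I$. The lemma follows by inclusion–exclusion. ∎

Consider a function $F(y,\phi,\dots)$ of a linear character $\phi$ of $H_y$ and further variables. Call it *accessible* if there is a uniform function $\tilde F(y,\gamma,\dots)$, with $\gamma\in M_n(R)$, such that
$$F(y,\phi,\dots)=\tilde F(y,\gamma,\dots)$$
whenever $\operatorname{tr}(\gamma\,\cdot)$ kills $\mathfrak h_y'$ and has the same pattern as $\phi$.

The indicator $\epsilon_z$ of the condition $\phi(K_z)=1$ is accessible. The operations of Lemma 2.1, applied in the further variables, preserve accessibility. Each form is represented by $q^{rd}/|\mathfrak h_y|$ matrices $\gamma$. Lemma 4.1 therefore gives:

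$$\text{the sum over }\phi\text{ of a complex-valued accessible function is uniform.}\tag{4.1}$$

### 4.2. The groups in $\mathcal Q$

Let $H=H_y\le Q\in\mathcal Q$ and $\theta=\operatorname{Ind}_H^Q\phi$. For $H_{y'}\le Q$, let $b(y')$ be the number of linear constituents of $\theta|_{H_{y'}}$, counted with multiplicity. Mackey's formula gives
$$b(y')=\frac1{|H||H'_{y'}|}\sum_{g\in Q}|H\cap gH'_{y'}g^{-1}|\,\epsilon_{(g,y')}.\tag{4.2}$$
Let $M\in\mathcal Q$ be normal in $Q$, and let $g\in N_G(M)$. Expanding the induced characters gives
$$\langle(\theta|_M)^g,\theta|_M\rangle=\frac1{|M||H|^2}\sum_{u,w\in Q}|H\cap M\cap x^{-1}Hx|\,\epsilon_{(x,M)},\qquad x=ugw.\tag{4.3}$$
Both quantities are thus accessible. Taking $M=Q$ and $g=1$ shows that irreducibility of $\theta$ is accessible.

If $\theta$ is irreducible, the number of pairs $(y',\phi')$ that induce it is
$$w(\theta)=\sum_{y':\,H_{y'}\le Q,\ |H_{y'}|=|H|}b(y'),$$
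which is also accessible. Let $\operatorname{Irr}^*Q$ be the set of irreducible characters induced from such pairs. Let $F$ be an accessible complex-valued function that depends on $(y,\phi)$ only through $\theta$. By (4.1),
$$\sum_{\theta\in\operatorname{Irr}^*Q}F(\theta)=\sum_{(y,\phi):\ \theta\text{ irreducible}}\frac{F(\theta)}{w(\theta)}\quad\text{is uniform.}\tag{4.4}$$

Take $F(\theta)=\theta(1)^2=[Q:H]^2$. By Lemma 3.2, the sum is $|Q|$ when $\mathcal O=W(k)$. By transfer it is always $|Q|$. Hence
$$\operatorname{Irr}^*Q=\operatorname{Irr}Q\quad\text{for all }Q\in\mathcal Q\text{ and all }\mathcal O\text{ with }p\text{ large}.\tag{4.5}$$

**Lemma 4.2.** *Let $\theta$ be irreducible, and let $M\in\mathcal Q$ be normal in $Q$. The condition that $\theta|_M$ is a multiple of a single irreducible character is accessible. When it holds, the image in $\mathrm{GL}_n(k)$ of the stabiliser of that character in $N_G(M)$ is accessible.*

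*Proof.* The constituents of $\theta|_M$ have a common degree $\delta$. By (4.5) for $M$ and Frobenius reciprocity,
$$\delta=\min\{[M:H_{y'}]:H_{y'}\le M,\ b(y')\ne0\}.$$
By Clifford's theorem, the number of distinct constituents is $\theta(1)^2/(\delta^2\langle\theta|_M,\theta|_M\rangle)$. If there is only one, its stabiliser consists of the $g$ for which (4.3) is non-zero. ∎

### 4.3. The whole group

We now iterate Clifford theory; a similar iteration is used in [AKOV2]. A *tower* is a sequence $(S_i,Q_i,\theta_i)_{i\ge0}$ with
$$S_0=G,\qquad Q_i=O_p(S_i),\qquad\theta_i\in\operatorname{Irr}Q_i,\qquad S_{i+1}=\operatorname{Stab}_{S_i}(\theta_i),$$
where $\theta_{i+1}$ lies over $\theta_i$. The $S_i$ decrease, and the $Q_i$ increase and contain $N$. So each tower is eventually constant, with a limit $(S,Q,\theta)$. The Clifford correspondence at each step, followed by Lemma 1.1(2), gives
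$$\zeta_G(s)=\sum_{\text{towers}}[G:S]^{-1-s}\,\theta(1)^{-s}\,\zeta_{S/Q}(s).\tag{4.6}$$
Call a tower *good* if every $Q_i$ lies in $\mathcal Q$.

**Lemma 4.3.** *If $\mathcal O=W(k)$ and $p$ is large, every tower is good.*

*Proof.* Call a subgroup $N\le S\le G$ *saturated* if $e^X\in S$, with $X$ nilpotent, implies $e^{cX}\in S$ for all $c\in R$. The group $G$ is saturated by Lemma 3.1(2). Let $S$ be saturated and $Q=O_p(S)$. It suffices to show that $Q\in\mathcal Q$, and that the stabiliser in $S$ of each $\theta\in\operatorname{Irr}Q$ is saturated.

The group $\bar Q$ is conjugate to a group of unitriangular matrices. By the Lazard correspondence, $\log\bar Q$ is a Lie ring. Let $V$ be its $k$-span. Then $\exp V$ is the $p$-group generated by the $e^{cX}$ with $c\in k$ and $X\in\log\bar Q$. By saturation it lies in $\bar S$, and it is normal there. So $\exp V=\bar Q$ and $Q\in\mathcal Q$.

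Write $Q=\exp\mathfrak q$, and suppose that $e^X\in S$ fixes $\theta_\Omega$. Since $\langle e^X\rangle Q$ is a $p$-group, Lemma 3.1 shows that $RX+\mathfrak q$ is a nil algebra with ideal $\mathfrak q$. Choose $f\in\Omega$. Some $e^{X'}\in e^XQ$ fixes $f$, and $X'\in X+\mathfrak q$. By Lemma 3.1(3), $f([X',\mathfrak q])=0$. Hence $e^{cX'}\in e^{cX}Q$ fixes $f$, and $e^{cX}$ fixes $\theta_\Omega$. ∎

Return to arbitrary $\mathcal O$, and let $Z(s)$ be the part of (4.6) coming from good towers.

In any tower, $Q\le S_{i+1}$, so $\theta|_{Q_i}$ is a multiple of $\theta_i$. Thus $(Q,\theta)$ determines the tower. We can decide as follows whether a given pair $Q\in\mathcal Q$, $\theta\in\operatorname{Irr}Q$ comes from a good tower. Start with $S_0=G$. At each step, check that $Q_i=O_p(S_i)$ lies in $\mathcal Q$, that $Q_i\le Q\le S_i$, and that $\theta|_{Q_i}$ has a single irreducible constituent. Let $S_{i+1}$ be the stabiliser of that constituent in $S_i$. Finally, check that $Q_i=Q$ eventually.

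All the subgroups in this procedure contain $N$, so they are determined by their images in $\mathrm{GL}_n(k)$. The outcome and the group $\bar S$ are therefore functions of $\bar G$, $\bar Q$ and the data in Lemma 4.2, with $M$ ranging over its possible values. Consequently the contribution of $(Q,\theta)$ to $Z(s)$ is accessible. By (4.4) and (4.5), $Z(s)$ is uniform, with $s$ as an auxiliary variable.

By Lemma 4.3 we have $Z(-2)=|G|$ when $\mathcal O=W(k)$. By transfer, this holds for all $\mathcal O$ with $p$ large. Every tower contributes positively to $\zeta_G(-2)=|G|$, so every tower is good. Thus $\zeta_G=Z$ is uniform. This proves Theorem 2.2, and with it Theorems A and B. ∎

## 5. Characters of unit groups

We turn to Theorem C. Put $R=\mathcal O_r$ and $A=M_n(R)$, where $n$ is now unrestricted. Write $\operatorname{len}$ for length over $R$, and let $\psi$ be an additive character of $R$ that is non-trivial on $\pi^{r-1}R$.

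The reduction in this section is modelled on the theory of algebra groups [Hal]. The identities in the next proof are the familiar relations for Dennis–Stein symbols.

**Lemma 5.1.** *Let $B$ be a finite $R$-algebra, $I$ a nilpotent ideal, and $\phi$ a linear character of $1+I$. For $a\in B$ and $b\in I$ put*
$$c(a,b)=\phi(1+ab)\,\phi(1+ba)^{-1}.$$
*Then $B_\phi=\{a:c(a,I)=1\}$ is an $R$-subalgebra containing $I$, and $B_\phi^\times$ is the stabiliser of $\phi$ in $B^\times$.*

*Proof.* Direct calculation gives
$$c(aa',b)=c(a,a'b)\,c(a',ba),\qquad c(a,b)\,c(a',b)=c(a+(1+ab)a',b).\tag{5.1}$$
For a unit $a$ we have $1+ab=a(1+ba)a^{-1}$. So a unit lies in $B_\phi$ exactly when it fixes $\phi$. In particular $1+I\subseteq B_\phi$.

The second identity with $a=1$ now gives $I\subseteq B_\phi$. The same identity then shows that $c(\cdot,b)$ is constant on cosets of $I$, and hence additive. The first identity gives closure under products. Clearly $R\subseteq B_\phi$. ∎

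**Proposition 5.2.** *Let $p\ge5$ and $\chi\in\operatorname{Irr}A^\times$. There are $R$-subalgebras $A=B_0\supseteq\dots\supseteq B_T=B$, nilpotent ideals $I_t$ of $B_{t-1}$ with $0=I_0\subset\dots\subset I_T=I$, and a linear character $\phi$ of $1+I$, with the following properties. Write $J$ for the radical of $B$, and $\bar B=B/J$.*

1. *$B_t=\{a\in B_{t-1}:c(a,I_t)=1\}$.*
2. *For some $\tau\in\operatorname{Irr}\bar B^\times$,*
$$\frac{|A^\times|}{\chi(1)}=(|I||J|)^{1/2}\,\frac{|\bar B^\times|}{\tau(1)}.\tag{5.2}$$
3. *If $\bar B$ is a product of matrix algebras over $k$, then $I=J$.*

*Proof.* Suppose $\chi$ is induced from an irreducible representation $\varrho$ of $B_t^\times$ in which $1+I_t$ acts by the scalars $\phi$. If there is a larger nilpotent ideal $I_{t+1}$ of $B_t$ with $\varrho(1+I_{t+1})$ abelian, choose a linear constituent on $1+I_{t+1}$. Then apply Lemma 5.1 and the Clifford correspondence. This process stops, and gives 1. At the last stage,

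$$\text{no ideal }I\subsetneq I'\subseteq J\text{ of }B\text{ has }\varrho(1+I')\text{ abelian}.\tag{5.3}$$

Let $V$ be the ideal $\{b\in J:Jb+bJ\subseteq I\}$. For $a\in J$ and $b\in V$, put $\omega(a,b)=\phi(1+ab)\phi(1+ba)^{-1}$. Since $c(B,I)=1$, we have $\omega(a,b)=1$ if either argument lies in $I$, and
$$\omega(xay,b)=\omega(a,ybx)\qquad(x,y\in B).\tag{5.4}$$
The second identity of (5.1) holds for $\omega$, as does its analogue in the other variable. They show that $\omega$ is biadditive.

Put $a'=(1+b)^{-1}a$, so that $a'\equiv a\pmod I$. Conjugation by $1+a$ takes $1+b+ba=(1+b)(1+ba')$ to $1+b+ab=(1+b)(1+a'b)$. Therefore
$$[\varrho(1+a),\varrho(1+b)]=\omega(a,b).$$

The left kernel $V^\perp\subseteq J$ is an ideal by (5.4), and $V^\perp\cap V=I$ by (5.3). Every minimal subbimodule of $J/I$ lies in $V/I$, so $V^\perp=I$. It follows that $|J/I|\le|V/I|$. Hence $V=J$, and $\omega$ is non-degenerate on $J/I$.

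There is thus a unique irreducible character of $1+J$ over $\phi$, of degree $|J/I|^{1/2}$. It is $B^\times$-invariant, and Lemma 1.1(1) gives (5.2).

Finally, suppose $\bar B$ is as in 3 and $J\ne I$. Let $I'/I$ be a minimal subbimodule of $J/I$. It is a space of rectangular matrices over $k$, with a simple factor of $\bar B$ acting on each side. Choose primitive idempotents $e,e'\in B$ for these two factors, with $e=e'$ if the factors coincide. Choose $b=ebe'$ spanning $e(I'/I)e'$. For $a\in I'$ we have $e'ae\in Rb+I$, so
$$\omega(a,b)=\omega(e'ae,b)=1.$$
By (5.4), $\omega(I',I')=1$. This contradicts (5.3). ∎

We record what (5.2) says about the part of the degree prime to $p$. Let $\mathcal H(\lambda)$ be the multiset of hook lengths of a partition $\lambda$.

By Green's classification [Gr], $\tau$ is described by a family of non-empty partitions $\lambda_\nu$. Each $\nu$ belongs to a simple factor $M_a(\mathbb F_{q^d})$ of $\bar B$ and has a degree $d_\nu$ divisible by $d$. The $\nu$ belonging to this factor satisfy $\sum d_\nu|\lambda_\nu|=ad$. Let $N_\nu\ge1$ be the multiplicity of the factor's simple module as a composition factor of $k^n$. Green's degree formula and a dimension count give
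$$\left(\frac{|A^\times|}{\chi(1)}\right)_{p'}=\prod_\nu\prod_{z\in\mathcal H(\lambda_\nu)}(q^{d_\nu z}-1),\qquad n=\sum_\nu N_\nu d_\nu|\lambda_\nu|.\tag{5.5}$$

For $q\ge5$ the numbers $q^j-1$, $j\ge1$, are multiplicatively independent. This follows from Zsigmondy's theorem for $j\ge3$, together with the fact that $q-1$ and $q+1$ do not have the same prime factors. Hence $\chi(1)$ determines the multiset $\biguplus_\nu d_\nu\mathcal H(\lambda_\nu)$.

## 6. A lemma on hook lengths

Write $[m]=\{1,\dots,m\}$.

**Lemma 6.1.** *Let $n_1,\dots,n_l\in\{1,2\}$ and $C>0$. There are infinitely many tuples $(m_1,\dots,m_l)$ of positive integers with the following properties.*

1. *No non-zero integer polynomial of degree at most two, with coefficients bounded by $C$, vanishes at $(m_i)$.*
2. *Suppose that non-empty partitions $\lambda_\nu$ and positive integers $d_\nu,N_\nu$ satisfy*
$$\biguplus_\nu d_\nu\mathcal H(\lambda_\nu)=\biguplus_i[m_i],\qquad\sum_\nu N_\nu d_\nu|\lambda_\nu|=\sum_in_im_i.\tag{6.1}$$
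*Then the $\nu$ can be numbered $1,\dots,l$ so that $d_i=1$, $N_i=n_i$, and $\lambda_i$ is a single row or column of length $m_i$.*

*Proof.* We may assume $C\ge17l^2$. Choose integers
$$3M/2>\mu_1>\dots>\mu_l>M$$
that have gaps at least $M/(4l)$ and satisfy 1. This is possible for large $M$: the number of candidates grows like $M^l$, while finitely many hypersurfaces contain only $O(M^{l-1})$ of them.

Put $m_i=K\mu_i$ with $K$ large. Property 1 follows by considering leading homogeneous parts. We prove 2. Below, $O(1)$ is independent of $K$ and of the family in (6.1).

*Step 1: partitions with $d_\nu=1$.* Together these have exactly $l$ corners, since corners are the hooks of length one. Each hook length occurs at most $l$ times.

Such a partition has at most $l$ distinct row lengths and at most $l$ distinct column lengths. If its Durfee square has side $s$, it therefore contains a square of side at least $s/l$ lying in rows of equal length and in columns of equal length. The hooks on the antidiagonal of this square have equal length. So $s\le l^2$.

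Consider a row or column of length $\xi$ that meets the Durfee square. Its boxes outside the square have $\xi-s$ distinct hook lengths, all in $[\xi]$. Thus the multiset of hooks with $d_\nu=1$ differs by $O(1)$ elements from $\biguplus[\xi]$. The union is over all such rows and columns, of which there are $O(1)$.

*Step 2: the lengths $\xi$.* Put $f(z)=\#\{i:m_i\ge z\}$ and $f^*(z)=\#\{\xi\ge z\}$. The difference $f-f^*$ is a step function with $O(1)$ steps. Outside $O(1)$ points, it equals the number of occurrences of $z$ coming from $\nu$ with $d_\nu\ge2$.

By the second equation of (6.1), only $O(1)$ indices $\nu$ contribute any $z\ge K/2$. The multiples of $c$ integers greater than one cannot cover a long interval. Indeed, replace each integer by a prime factor; by inclusion–exclusion, at least $2^{-c}L-2^c$ of any $L$ consecutive integers are uncovered.

It follows that $f=f^*$ on $[K/2,\infty)$ outside $O(1)$ points. Since $f^*$ is non-increasing, $f^*\ge l=f$ on $[1,K/2]$. Hence $f=f^*$ everywhere outside $O(1)$ points. So $l$ of the lengths $\xi$ equal $m_i+O(1)$, one for each $i$, and the others are $O(1)$.

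*Step 3: the exact shapes.* No partition has both a long row and a long column, since it would then have a hook longer than $m_1$. Transpose so that only long rows occur. Each long row ends in a corner, and this accounts for all $l$ corners. So the partitions with $d_\nu=1$ have no other rows.

These partitions divide $\{1,\dots,l\}$ into sets $S$. Let $x_i=m_i-u_i$, with $u_i=O(1)$, be their first-column hook lengths. The partition belonging to $S$ has size $\sum_{i\in S}x_i-\binom{|S|}2$. Its hook multiset is $\biguplus_{i\in S}[x_i]$ with the differences $x_i-x_j$, for $i<j$ in $S$, removed.

These differences are less than $m_l$. If $u_i<0$, then $m_i+1$ would occur at least $i$ times, which is impossible. So $u_i\ge0$. The elements of (6.1) coming from $d_\nu\ge2$ are exactly
$$m_i-w\quad(0\le w<u_i),\qquad x_i-x_j\quad(i<j\text{ in the same }S).$$
By the choice of $\mu$, none of these is two or three times another. A partition with more than one box has a hook of length two or three, as well as one of length one. So each listed number is the degree $d_\nu$ of a one-box partition. Call the corresponding multiplicities $N_{iw}$ and $N_{ij}$, and call the multiplicity belonging to $S$ by the name $N_S$.

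*Step 4: the size equation.* The second equation of (6.1) reads
$$\sum_SN_S\Big(\sum_{i\in S}x_i-\tbinom{|S|}2\Big)+\sum N_{iw}(m_i-w)+\sum N_{ij}(x_i-x_j)=\sum_in_im_i.$$
Every $d_\nu|\lambda_\nu|$ is at least $KM/(5l)$, and the right side is at most $3lKM$. So $\sum N_\nu\le15l^2$. For large $K$, the constant terms and the coefficients of $K$ agree separately. By the choice of $\mu$, so do the coefficients of each $\mu_i$. For $i=\min S$ this gives
$$N_S+\sum_wN_{iw}+\sum_{j\in S,\ j>i}N_{ij}=n_i\le2.$$

Hence $|S|\le2$. If $S=\{i<j\}$, then $N_S=N_{ij}=1$ and $u_i=0$. The terms belonging to $S$ then contribute at most $(-u_j-1)+u_j=-1$ to the constant term. If $S=\{i\}$, they contribute at most $-u_i$.

The constant term is zero. So every $S$ is a singleton and every $u_i$ is zero. This proves 2. ∎

## 7. Proof of Theorem C

Assume $r\ge2$ and $p>4r$. For square matrices $\beta,\beta'$ over $R$, possibly of different sizes, put
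$$h(\beta,\beta')=\operatorname{len}\{X:\beta X=X\beta'\}.$$
This is symmetric by trace duality. For companion matrices of monic polynomials $P$ and $P'$, it equals $\operatorname{len}R[x]/(P,P')$.

Given $n_i\in\{1,2\}$, symmetric integers $h_{ij}$ and positive integers $m_i$, put $n=\sum n_im_i$ and
$$E=\frac12\sum_{i,j}(rn_in_j+h_{ij})m_im_j-\sum_im_i^2,\qquad \Delta=\frac{|\mathrm{GL}_n(R)|}{q^E\prod_i|\mathrm{GL}_{m_i}(q)|}.$$
The number $\Delta$ depends on $R$ only through $q$ and $r$.

We use two standard facts. First, let $\beta$ lie in a matrix algebra $A'$ over $R$, with centraliser $Z$. Let $\perp$ refer to the form $\operatorname{tr}(\beta[X,Y])$ on $A'$. For a submodule $L$, the module $L^\perp$ is the trace-annihilator of $[\beta,L]$. Hence
$$\operatorname{len}L^\perp=\operatorname{len}A'-\operatorname{len}L+\operatorname{len}(L\cap Z).\tag{7.1}$$

Second, let $\mathfrak n$ be a finite non-unital $R$-algebra with $\mathfrak n^p=0$. The Lazard correspondence and the orbit method apply to $1+\mathfrak n$ [BS]. Its irreducible characters correspond to the orbits $\Omega$ of additive characters of $\mathfrak n$, and are given by $|\Omega|^{-1/2}\sum_{\eta\in\Omega}\eta\circ\log$. The size of the orbit of $\eta$ is the index of the radical of $\eta([\cdot,\cdot])$. In particular, a linear character composed with $\exp$ is additive.

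### 7.1. From matrices to a degree

**Proposition 7.1.** *Let $P_i\in R[x]$ be monic of degree $n_i\in\{1,2\}$, with $P_i\equiv x^{n_i}\pmod\pi$. Suppose the $P_i$ are pairwise distinct modulo $\pi^{r-1}$, and put $h_{ij}=\operatorname{len}R[x]/(P_i,P_j)$. Then $\Delta$ is an irreducible character degree of $\mathrm{GL}_n(R)$ for all $(m_i)$.*

*Proof.* Let $\beta\in A$ be the action of $x$ on $\bigoplus_i(R[x]/P_i)^{m_i}$. Its centraliser $Z$ has length $\sum h_{ij}m_im_j$. Put
$$S=\{a\in A:[\beta,a]\in\pi^{r-1}A\}+\pi A,$$
and let $\mathfrak j$ be the radical of this algebra.

Modulo $\pi^{r-1}$, the modules $R[x]/P_i$ are pairwise non-isomorphic, and their endomorphism rings are local with residue field $k$. So $S/\mathfrak j=\prod M_{m_i}(k)$, and $Z$ surjects onto this quotient.

Modulo $\pi$, the block entries of elements of $\mathfrak j$ are non-isomorphisms between the $k[x]$-modules $k$ and $k[x]/x^2$. A composite of three such maps is zero. Therefore $\mathfrak j^{3r}=0$.

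Let $\theta_0\in\operatorname{Irr}(1+\pi A)$ and $\theta\in\operatorname{Irr}(1+\mathfrak j)$ correspond to $\psi(\operatorname{tr}(\beta\,\cdot))$. The stabiliser of $\theta_0$ in $A^\times$ is $S^\times=Z^\times(1+\mathfrak j)$. The character $\theta$ lies over $\theta_0$ and is $S^\times$-invariant. By Lemma 1.1(1) it extends to $S^\times$, and the extension induces an irreducible character $\chi$ of $A^\times$.

Put $\sigma=\sum m_i^2$. Since $Z\subseteq\mathfrak j^\perp\subseteq(\pi A)^\perp\subseteq S$, equation (7.1) gives
$$\operatorname{len}(\mathfrak j\cap\mathfrak j^\perp)=\operatorname{len}\mathfrak j^\perp-\sigma=\operatorname{len}A-\operatorname{len}\mathfrak j+\operatorname{len}Z-2\sigma.$$
As $\theta(1)^2=[\mathfrak j:\mathfrak j\cap\mathfrak j^\perp]$, we obtain $|\mathfrak j|/\theta(1)=q^E$. Thus $\chi(1)=\Delta$. ∎

### 7.2. From a degree to matrices

**Proposition 7.2.** *Fix $r$, $(n_i)$ and $(h_{ij})$. Assume that*
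$$h_{ij}\ne h_{ii}-1\quad\text{whenever }i\ne j\text{ and }n_i=n_j.\tag{7.2}$$
*For infinitely many $(m_i)$ the following holds. If $\Delta$ is an irreducible character degree of $\mathrm{GL}_n(R)$, then there are $\beta_i\in M_{n_i}(R)$ with $h(\beta_i,\beta_j)=h_{ij}$ for all $i,j$.*

*Proof.* Choose $(m_i)$ by Lemma 6.1, with $C$ large in terms of $r$ and the $h_{ij}$. Apply Proposition 5.2 to a character of degree $\Delta$. Then (5.5) gives (6.1).

By Lemma 6.1, every $d_\nu$ is one. So $\bar B$ is a product of matrix algebras over $k$, and $I=J$. The partitions are rows and columns. Hence $\tau$ is parabolically induced from a character of $\prod\mathrm{GL}_{m_i}(q)$ whose factors are linear characters or twists of Steinberg characters.

Write $1\in B$ as a sum of orthogonal primitive idempotents, and allot $m_i$ of them, from the appropriate simple factor, to each $i$. Let $e_i$ be one of those allotted to $i$. Its rank is $N_i=n_i$. Put $J_{ij}=\operatorname{len}e_iJe_j\le4r$. Let $\varepsilon_{ij}=1$ if $i$ and $j$ belong to the same simple factor, and $\varepsilon_{ij}=0$ otherwise. Equation (5.2) becomes
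$$E=\sum_{i,j}J_{ij}m_im_j+\sum_{i<j}\varepsilon_{ij}m_im_j-\sum_{i\text{ Steinberg}}\binom{m_i}2.$$

By Lemma 6.1(1) we may compare coefficients. The linear terms show that there are no Steinberg factors. The quadratic terms give
$$2J_{ii}+2=rn_i^2+h_{ii},\qquad J_{ij}+J_{ji}+\varepsilon_{ij}=rn_in_j+h_{ij}\quad(i\ne j).\tag{7.3}$$
Suppose $\varepsilon_{ij}=1$ with $i\ne j$. Then $e_i$ and $e_j$ are conjugate in $B$, so $n_i=n_j$ and $J_{ij}=J_{ji}=J_{ii}$. This gives $h_{ij}=h_{ii}-1$, contrary to (7.2). Hence the $e_i$ belong to distinct factors.

We now construct the matrices. Let $f=e_i$ or $f=e_i+e_j$ with $i\neq j$. Then $fJf$ is a nilpotent algebra of matrices of size at most four, so $(fJf)^{4r}=0$. Thus $\phi\circ\exp$ is additive on $fJf$. Choose $\beta_i\in e_iAe_i\cong M_{n_i}(R)$ with
$$\phi(\exp X)=\psi(\operatorname{tr}\beta_iX)\qquad(X\in e_iJe_i).$$
For $X\in e_iJe_j$ with $i\ne j$, we have $\phi(1+X)=c(e_i,X)=1$. Put $\beta=\beta_i$ or $\beta=\beta_i+\beta_j$, according to the choice of $f$. Then $\phi(\exp X)=\psi(\operatorname{tr}\beta X)$ on all of $fJf$.

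Let $a\in fB_{t-1}f$. Since $f\in B_t$, equation (5.1) gives $c(a,b)=c(a,fbf)$ for $b\in I_t$. For $b\in fI_tf$, expanding $\log(1+ab)-\log(1+ba)$ gives
$$c(a,b)=\psi(\operatorname{tr}\beta[a,b^*]),\qquad b^*=b-\tfrac12bab+\tfrac13babab-\cdots.$$
The map $b\mapsto b^*$ is a bijection of the nilpotent ideal $fI_tf$. So Proposition 5.2(1) says that
$$fB_tf=fB_{t-1}f\cap(fI_tf)^\perp,$$
where $\perp$ is taken in $fAf$. By induction, $fBf=(fJf)^\perp$.

The centraliser $Z$ of $\beta$ in $fAf$ therefore lies in $fBf$. It contains the idempotents that make up $f$, so $fBf=Z+fJf$. Combining this with (7.1) yields
$$2\operatorname{len}fBf=\operatorname{len}fAf+\operatorname{len}Z.$$
For $f=e_i$ this reads $2J_{ii}+2=rn_i^2+h(\beta_i,\beta_i)$. For $f=e_i+e_j$, subtracting the diagonal terms gives $J_{ij}+J_{ji}=rn_in_j+h(\beta_i,\beta_j)$. Now compare with (7.3). ∎

### 7.3. A configuration that detects the characteristic

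Let $r=10$ or $r\ge12$. There is an integer $\rho$ with
$$2\rho+2\le r\le3\rho-2.$$
Over $R=k[t]/t^r$, consider the polynomials
$$X_a=x-at^\rho\quad(a\in\mathbb F_p),\qquad Y_{ab}=X_aX_b\quad(\{a,b\}\subseteq\mathbb F_p,\ a\ne b).$$
They are distinct modulo $t^{r-1}$. Let $(n_i)$ and $(h_{ij})$ be their degrees and the associated lengths. Among these lengths are
$$h(X_a,X_a)=r,\quad h(X_a,X_b)=\rho,\quad h(Y_{ab},Y_{ab})=2r,\quad h(X_a,Y_{ab})=r\qquad(a\ne b),\tag{7.4}$$
$$h(Y_{ab},Y_{cd})=4\rho\quad\text{if }a+b=c+d\text{ and }\{a,b\}\ne\{c,d\}.\tag{7.5}$$
For (7.5), note that the difference of the two quadratics is a unit times $t^{2\rho}$.

The difference of any two distinct quadratics in our list is not divisible by $t^{2\rho+1}$. So their $h$ is at most $r+2\rho\le2r-2$. Since also $\rho\le r-2$, condition (7.2) holds.

Take $(m_i)$ as in Proposition 7.2. By Proposition 7.1, $\Delta$ is an irreducible character degree of $\mathrm{GL}_n(k[t]/t^r)$. Suppose it is also one of $\mathrm{GL}_n(W_r(k))$. By Proposition 7.2, there are scalars $s_a$ and $2\times2$ matrices $y_{ab}$ over $W_r(k)$ satisfying (7.4) and (7.5). In particular, $v(s_a-s_b)=\rho$ for $a\neq b$.

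Any $2\times2$ matrix can be written as $y=c+p^iy'$, with $c$ scalar, $0\le i\le r$, and $y'$ non-scalar modulo $p$. Then $h(y,y)=2r+2i$. So $y_{ab}$ is non-scalar modulo $p$, and is conjugate to the companion matrix of its characteristic polynomial $P_{ab}$.

By (7.4), $P_{ab}(s_a)=P_{ab}(s_b)=0$. Subtracting these equations gives $(s_a-s_b)(s_a+s_b-\operatorname{tr}y_{ab})=0$. Since $r-\rho\ge\rho+2$,
$$\operatorname{tr}y_{ab}\equiv s_a+s_b\pmod{p^{\rho+2}}.$$

In the situation of (7.5), put $\delta=\operatorname{tr}y_{ab}-\operatorname{tr}y_{cd}$, with the convention $v(0)=r$. The element $P_{ab}-P_{cd}$ spans a submodule of length at least $r-v(\delta)$ in $W_r(k)[x]/P_{ab}$. Hence $4\rho\le r+v(\delta)$, and so $v(\delta)\ge\rho+2$. We conclude that
$$s_a+s_b\equiv s_c+s_d\pmod{p^{\rho+2}}.$$

Apply this to the pairs $\{a,a+3\}$ and $\{a+1,a+2\}$. The differences $D_a=s_{a+1}-s_a$ satisfy $D_{a+2}\equiv D_a\pmod{p^{\rho+2}}$. Since $p$ is odd, they are all congruent. Therefore
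$$0=\sum_{a\in\mathbb F_p}D_a\equiv pD_0\pmod{p^{\rho+2}}.$$
But $v(pD_0)=\rho+1$. This contradiction shows that $\Delta$ is not an irreducible character degree of $\mathrm{GL}_n(W_r(k))$. There are infinitely many choices of $(m_i)$, and hence of $n$. This proves Theorem C. ∎
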